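\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\def\negl{O(h^{-\infty})}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cU{\mathcal U}
\def\fX{\mathfrak X}
\def\fL{\mathfrak L}
\def\ft{\mathfrak t}
\def\fm{\mathfrak m}

\title{\bf Recurrence and scaling limit of the\\ true self-avoiding walk on strips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the continuous-time true self-avoiding walk on a ladder, or on any other connected $\Z$-periodic graph with finite cross-section, started with zero local time. For every strength of the repulsion, we prove that the walk is recurrent and that it converges under $t^{2/3}$ scaling to the true self-repelling motion of T\'oth and Werner. Its local time profiles converge jointly to coalescing reflected and absorbed Brownian motions. An entropy estimate replaces the Markov description of local times that is available on $\Z$.
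\end{abstract}

\section{Introduction}

The true self-avoiding walk of Amit, Parisi and Peliti \cite{APP} is a random walk that is pushed away from the places where it has spent the most time. For a version on $\Z$ with repulsion on edges, T\'oth \cite{T} proved that the displacement is of order $t^{2/3}$. T\'oth and Werner \cite{TW} constructed the limiting process, the true self-repelling motion, and Kosygina and Peterson \cite{KP} proved convergence to it. Erschler, T\'oth and Werner \cite{ETW} asked whether this limit is stable under changes of the microscopic model. We prove such stability for the continuous-time walk when $\Z$ is replaced by an arbitrary one-dimensional periodic graph.

The simplest new case is the ladder $\Z\times\{1,2\}$. Let $X_t$ be the position of the walker and $\ell_t(x)$ the time it has spent at $x$ up to time $t$. Fix $\beta>0$. The walker jumps from $x$ to a neighbor $y$ at rate $w_{xy}(\ell_t)$, where
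\begin{equation}\label{model}
w_{xy}(\ell)=e^{\beta(\ell(x)-\ell(y))},\qquad d\ell_t(x)={\bf 1}_{\{X_t=x\}}\,dt .
\end{equation}
Thus each jump goes to a neighbor $y$ chosen with probability proportional to $e^{-\beta\ell_t(y)}$. The rates are at most $e^{\beta t}$, so there is no explosion. On $\Z$ this is the model of T\'oth and Vet\H o \cite{TV}, who proved a Ray--Knight theorem for it and a limit theorem for the position at exponential times.

The proofs in \cite{T,TV,KP} use the fact that a walker on $\Z$ must come back through the edge by which it left. The differences of neighboring local times, each run on its own clock, are then independent Markov processes, and the local time profile at an inverse local time is a Markov chain in the space variable. This structure is lost on the ladder. We know of no earlier proof that the walk \eqref{model} on the ladder, started from $\ell_0=0$, is recurrent, or even that it has zero speed.

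We work in the following generality. A \emph{strip} is a connected graph with vertex set $\Z\times\{1,\dots,q\}$ that is invariant under translation of the first coordinate, in which each \emph{cell} $\{j\}\times\{1,\dots,q\}$ is connected, and in which edges join only vertices in the same or in consecutive cells. Every connected locally finite graph on which $\Z$ acts freely with finitely many orbits is a strip: choose a connected set meeting each orbit once, and take the union of sufficiently many consecutive translates as a cell. Examples are $\Z\times G$ for a finite connected graph $G$, and $\Z$ with jumps of length up to any fixed bound.

Let $\bar X_t$ be the first coordinate of $X_t$, and start from $X_0=(0,1)$ and $\ell_0=0$. Our main result, Theorem \ref{main}, says that on every strip and for every $\beta>0$ the walk is recurrent, and that as $N\to\infty$,
\begin{equation}\label{limit}
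\left(\frac{\bar X_{q\sigma N^3t}}{N^2},\ \frac{\ell_{q\sigma N^3t}(X_{q\sigma N^3t})}{\sigma N}\right)_{t\ge0}
\Longrightarrow\ \big(\fX_t,\fL_t(\fX_t)\big)_{t\geq 0}
\end{equation}
in the topology of locally uniform convergence. Here $\fX$ is the true self-repelling motion and $\fL$ is its local time. The graph and $\beta$ enter only through $q$ and a constant $\sigma\in(0,\infty)$.

In Section \ref{sec:gibbs} we describe a gradient Gibbs measure on the strip and define $\sigma$. This is the measure that is stationary for the environment seen from the walker; see \cite{TV} and Horv\'ath, T\'oth and Vet\H o \cite{HTV}. The zero profile is singular with respect to it, so estimates for the stationary process do not apply to our walk. Section \ref{sec:grad} contains a bound on the gradients of $\ell_t$ that does not use stationarity.

Section \ref{sec:eq} is the core of the paper. Theorem \ref{equil} shows that wherever the walk has spent time at least $h$, the profile has the Gibbs distribution, up to an error smaller than any power of $h$. We compare the entropy produced in a stretch of cells with the entropy carried across its ends. The only substitute for the tree structure is that crossings of a cut alternate in direction.

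Theorem \ref{equil} gives no information where the walk has spent little time. By itself it would allow the walker to run across a long interval and leave only a thin trail. We exclude this in Section \ref{sec:cross}. In Section \ref{sec:conv} we identify the limit of the profiles and deduce \eqref{limit}.

Two restrictions should be noted. We use the exponential form of the rates, chiefly in Section \ref{sec:grad}, and we leave open the general increasing rates allowed in \cite{TV}. We also use continuous time, and our results do not cover the original discrete-time walk of \cite{APP}.

\medskip

Other functional limit theorems for self-repelling nearest-neighbor walks on $\Z$ appear in \cite{NR,KMMP}, and recurrence on trees is treated in \cite{Ng}. For models with no Ray--Knight structure, \cite{TTV,HTV} obtain bounds and limit theorems in the stationary regime. The comparison of entropy production with boundary flux goes back to Holley and Stroock \cite{HS}; see \cite{MT} for a recent quantitative use. The iteration in Section \ref{sec:eq} is Widman's hole-filling argument \cite{W}. The idea of deriving a functional limit theorem from a joint Ray--Knight theorem and control of the merging points is taken from \cite{KP}.

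\section{The Gibbs measure}\label{sec:gibbs}

This section fixes notation and collects the facts about the Gibbs measure that we need.

A \emph{profile} is a real function $\ell$ on the vertices. We write $\ell^j$, $\ell^{\le j}$ and $\ell^{<j}$ for its restrictions to the indicated cells, and $S_j(\ell)=\ell(j,1)$. The differences along edges are denoted $\nabla_e\ell$, and their absolute values are called \emph{gradients}. If all gradients are at most $m$, then values in cells at distance $d$ differ by at most $q(d+1)m$. The \emph{shape} of cell $j$ is $\omega^j=\ell^j-S_j(\ell)\in\R^{q-1}$.

The letters $c,C$ denote positive constants that may change from line to line. We omit integer parts. A quantity is \emph{negligible}, written $\negl$, if it is $O(h^{-K})$ for every $K$. The mirror image of a strip is a strip, so every statement below has a version with left and right exchanged.

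Let $H(\ell)=\sum_e \frac2\beta\cosh(\beta\nabla_e\ell)$, where the sum is over the unoriented edges of the region under consideration. Then
\begin{equation}\label{dH}
\frac{\partial H}{\partial \ell(x)}=\sum_{y\sim x}(w_{xy}-w_{yx}).
\end{equation}
Let $U(\ell^0)$ be the contribution to $H$ of the edges inside cell $0$, and $U'(\ell^0,\ell^1)$ that of the edges between cells $0$ and $1$. The measure $\mu(d\omega)=e^{-U(\omega)}d\omega$ on shapes is finite, and the kernel $k(\omega,\omega')=\int_\R e^{-U'(\omega,\omega'+s)}ds$ is bounded and strictly positive. By Jentzsch's theorem (see \cite[Section V.6]{Sch}), it has a simple dominant eigenvalue $\lambda>0$ with bounded positive right and left eigenfunctions $\psi$ and $\psi^*$. With the normalization $\int\psi\psi^*d\mu=1$, the iterated kernels satisfy
\begin{equation}\label{gap}
\sup_{\omega,\omega'}|\lambda^{-n}k_n(\omega,\omega')-\psi(\omega)\psi^*(\omega')|\le C\theta^n
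\end{equation}
for some $\theta<1$. Restricting the integrals in the eigenvalue equations to a bounded set gives
\begin{equation}\label{psi}
\psi(\omega)\wedge\psi^*(\omega)\ge \exp(-Ce^{\beta qm})\quad\text{if the gradients of $\omega$ are at most $m$.}
\end{equation}

Define a Markov kernel by
\[
p(\ell^0,d\ell^1)=\lambda^{-1}e^{-U'(\ell^0,\ell^1)-U(\ell^1)}\frac{\psi(\omega^1)}{\psi(\omega^0)}\,d\ell^1 .
\]
For the chain started from shape $\omega$, the shape $\omega^n$ has $\mu$-density $\lambda^{-n}k_n(\omega,\cdot)\psi/\psi(\omega)$. In particular $\E[1/\psi(\omega^n)]\le C/\psi(\omega)$. Together with \eqref{gap}, this gives the following properties.
\begin{enumerate}
\item[(G1)] The law of $\omega^n$ is within $C\theta^n/\psi(\omega)$ of $\psi\psi^*\mu$ in total variation.
\item[(G2)] Conditioning on $\omega^n$ changes the law of $(\ell^1,\ell^2)$ by at most $C\theta^n/(\psi(\omega)\psi^*(\omega^n))$ in total variation.
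\item[(G3)] If $e$ is an oriented edge not contained in cell $0$, then $\P(w_e>t)\le Ce^{-ct}/\psi(\omega)$.
\end{enumerate}

Let $\Pi$ be the law of $\nabla\ell$ for the stationary two-sided chain. It is exponentially mixing, it is invariant under $\ell\mapsto-\ell$, and $\Pi(w_e>t)\le Ce^{-ct}$. Its mirror image is the corresponding measure for the mirrored strip. Set
\[
\sigma^2=\lim_{n\to\infty}n^{-1}\,\Pi\big[(S_n-S_0)^2\big]<\infty .
\]
To see that $\sigma>0$, let
\begin{equation}\label{J}
J_j=\sum (w_{xy}-w_{yx}),
\end{equation}
where the sum is over edges with $x$ in cell $j$ and $y$ in cell $j+1$. Integration by parts in the direction that raises all cells to the right of $j$ gives $\Pi[J_j(S_n-S_0)]=-1$ for $0\le j<n$, and $\Pi[J_iJ_j]=0$ for $i\ne j$. Hence $\sigma^2\ge1/\Pi[J_0^2]$ by the Cauchy--Schwarz inequality. By the invariance principle for mixing sequences \cite{H}, $(S_{nt}-S_0)/(\sigma\sqrt n)$ converges under $\Pi$ to standard Brownian motion.

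We will need two polynomial lower bounds. Say that cell $y$ is \emph{$(n,C_0)$-level} for a profile $g$ if
\[
|S_{y-d}(g)-S_y(g)|\le C_0+\sqrt d\quad(0\le d\le n),\qquad |\nabla_eg|\le C_0\sqrt{\log(2+d(e,y))}
\]
for all edges $e$ within cells $y-n,\dots,y+1$. Here and below $d(\cdot,\cdot)$ is distance measured in cells.

\begin{lemma}\label{lower}
{\rm (i)} There are $C_0$ and $C$ such that cell $0$ is $(n,C_0)$-level with $\Pi$-probability at least $n^{-C}$ for all large $n$.

{\rm (ii)} Let $\Sigma_k$ be either $S_k-S_0$ under $\Pi$ or the difference of two independent copies of this sequence. For large $u$ and all $n\ge u^2$,
\[
\P\big(\Sigma_k\ge -u/4\text{ for }0\le k\le u^2,\ \ \Sigma_k\ge3u\text{ for }u^2\le k\le n\big)\ge c\,(u^2/n)^{3/4}.
\]
\end{lemma}

\begin{proof}
We use the following observation, here and in Section \ref{sec:cross}. Let $h_i=K^ih_0$ with $K>1$, let $\vartheta>0$, and suppose that $P_0\ge c$ and
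\begin{equation}\label{iter}
P_{i+1}\ge2\vartheta P_i-O(h_i^{-\infty}).
\end{equation}
If $h_0$ is large, the error is at most $c\vartheta^{i+1}$ for every $i$, and so $P_i\ge c\vartheta^i$ by induction.

(i) Let $n_i=4^in_0$. Let $\cA_i$ be the event that cell $0$ is $(n_i,C_0)$-level and $|S_{-n_i}-S_0|\le C_0+\sqrt{n_i}/2$. With probability bounded below, $S_{-d}$ oscillates by at most $\sqrt{n_i}/4$ over $n_i+n_i^{1/4}\le d\le n_{i+1}$. This event is independent of $\cA_i$ up to a negligible error. Outside a negligible event, all gradients at distances $n_i$ to $n_{i+1}$ are at most $\sqrt{\log n_i}$, and then the $n_i^{1/4}$ skipped cells contribute at most $\sqrt{n_i}/4$. So \eqref{iter} holds for $P_i=\Pi(\cA_i)$, uniformly in $C_0\ge1$. Choose $n_0$ large, and then $C_0$ so that $P_0\ge1/2$.

(ii) Let $h_i=K^iu$. Let $\cA_i$ be the event that the stated inequalities hold for $k\le h_i^2$ and that $\Sigma_{h_i^2}\ge5h_i$. Then $\P(\cA_0)\ge c$. After time $h_i^2$, skip $\sqrt{h_i}$ steps, and require that the increment over the remaining time up to $h_{i+1}^2$ stays above $-h_i$ and ends above $5Kh_i$. The corresponding Brownian probability is at least $c/K$, which exceeds $3K^{-3/2}$ for large $K$. As in (i), we obtain \eqref{iter} with $\vartheta=K^{-3/2}$.
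\end{proof}

\section{Gradient bounds}\label{sec:grad}

Until the proof of Theorem \ref{main}, the walk lives on a \emph{segment}, that is, on the subgraph formed by finitely many consecutive cells. We allow an arbitrary starting vertex and an arbitrary initial profile $\ell_0=g$, and we write $Z_t=\ell_t-g$ for the occupation time. Our estimates are uniform in the segment and in the starting vertex.

If $Z_\infty(x)=\infty$ and $y\sim x$, then $Z_\infty(y)=\infty$ almost surely. Otherwise $y$ would be entered infinitely often while its exit rate stayed bounded. So on a segment all occupation times tend to infinity. An \emph{inverse local time} at $x$ is the first time at which $Z_t(x)$ reaches a given positive value. It is finite, and the walker is at $x$ at that time.

\begin{lemma}\label{grad}
There is $m_0$ such that the following holds for $m\ge m_0$ and $T\ge1$. Let $W$ be an interval of at most $T$ cells, and suppose that $|\nabla_eg|\le m+d(e,W)$ for all $e$. Let $\tau$ be the time at which the occupation time of a given vertex of $W$ reaches $T$. Then, outside an event of probability $CT^2\exp(-e^{\beta m/3})$,
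\[
|\nabla_e\ell_t|<m+1+d(e,W)\qquad\text{for all $e$ and all $t\le\tau$.}
\]
\end{lemma}

\begin{proof}
Fix an oriented edge $e=(x,y)$ and put $L=m+1+d(e,W)$. Let $B$ consist of the cells within distance $5q$ of the cell of $x$. Divide time into consecutive \emph{epochs}, in each of which the walker spends one unit of time in $B$. Let $\ell^\circ$ be the profile at the start of an epoch. Call a jump $x'\to y'$ inside $B$ \emph{steep} if $\ell^\circ(x')-\ell^\circ(y')\ge L/2$, and \emph{gentle} otherwise.

Heights in $B$ change by at most $1$ during an epoch. So the number of gentle jumps is dominated by a Poisson variable with mean $Ce^{\beta L/2}$. If $\ell^\circ(x)-\ell^\circ(y)\ge L-2$, then the rate of $e$ is at least $e^{\beta(L-3)}$ throughout the epoch. For any fixed $c>0$ and large $L$, Poisson tail bounds therefore show that the following holds outside an event of conditional probability $\exp(-e^{\beta L/2})$:
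\begin{quote}
$(*)$ If $\ell^\circ(x)-\ell^\circ(y)\ge L-2$ and the walker spends time at least $c/L$ at $x$ during the epoch, then it makes two jumps along $e$ with no gentle jump between them.
\end{quote}

Suppose that the bound of the lemma first fails at $e$, before $\tau$, with $\ell(x)-\ell(y)=L$. Up to that time the gradients in $B$ are at most $2L$, and at most $C(T+L)L$ epochs have elapsed. While $\ell(x)$ gains its last unit, we have $\ell(x)-\ell(y)\ge L-1$, and the total time spent in $B$ is at most $CL$. So some epoch satisfies the hypotheses of $(*)$.

The conclusion of $(*)$ is impossible for this epoch. Between the two jumps, every jump inside $B$ lowers the value of $\ell^\circ$ at the walker by at least $L/2$. The walker must therefore leave $B$ before it returns to $x$. It does so through a cell at distance $5q$, in which all values of $\ell^\circ$ are then at most $\ell^\circ(x)-5qL/2+2qL$. From that cell it must return through $B$ to the cell of $x$, where it arrives at a vertex with $\ell^\circ\le\ell^\circ(x)-3qL$. But values within a cell differ by at most $2qL$.

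Thus a failure at $e$ forces $(*)$ to fail in one of the first $C(T+L)L$ epochs. We conclude by summing over epochs and edges.
\end{proof}

\section{Local equilibrium}\label{sec:eq}

We now show that the profile at an inverse local time has distribution $\Pi$ wherever the occupation time is large.

Fix $A\ge1$ and an integer $n\ge1$. For large $h$ put
\[
m=(\log h)^{2/3},\qquad r=h^{1/10}.
\]
Let $a_0+4r\le b_0\le a_0+h^A$, and suppose that the segment contains the interval $W$ of cells $a_0,\dots,b_0+r+1$. Assume that
\begin{equation}\label{hyp}
|\nabla_eg|\le m+d(e,W)\qquad\text{for all }e.
\end{equation}
Let $\tau_1,\dots,\tau_n$ be inverse local times at vertices in cells $\le a_0$; they need not occur in this order. Let $\cG$ be the $\sigma$-field generated by $\ell^{\le a_0}_{\tau_1},\dots,\ell^{\le a_0}_{\tau_n}$.

\begin{theorem}\label{equil}
From $\ell_{\tau_1}$ and independent auxiliary random variables one can construct a profile $\wt\ell$ on cells $a_0+4r,\dots,b_0$ with the following properties.
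\begin{enumerate}
\item[\rm(i)] $|\wt\ell-\ell_{\tau_1}|\le1$ on these cells, up to the first $j\ge a_0+4r$ with $Z_{\tau_1}(j,1)<h$.
\item[\rm(ii)] Let $\varphi$ be measurable with values in $[0,1]$. Let $B\in\cG$ be an event on which $Z_{\tau_1}(a_0,1)\ge2h$ and $\max_iZ_{\tau_i}(a_0,1)\le h^A$. Then
\[
\E\big[\varphi(\nabla\wt\ell\,);B\big]=\Pi[\varphi]\,\P(B)+\negl .
\]
\end{enumerate}
The error bound depends only on the strip, $\beta$, $A$ and $n$.
\end{theorem}

\begin{proof}
Here is the plan. We define the entropy $D_b$ dissipated by the marginal law of the cells $\le b$. It is essentially increasing in $b$, and $D_b-D_a$ is bounded by the initial entropy between $a$ and $b$ plus two boundary fluxes (Step 3). Each flux is bounded by the dissipation nearby (Step 4), and this lets us remove the fluxes from the estimate (Step 5). Repeating the estimate over successive time intervals makes the entropy negligible (Step 6). Finally, a stretch in equilibrium transmits no information, which takes care of the times $\tau_i$ that come after $\tau_1$ (Step 7).

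\medskip\noindent{\it Step 1: regularization.}
Let $\eps=\exp(-(\log h)^2)$. Add to $g$ independent uniform variables on $[0,\eps]$ at the vertices of cells $a_0+1,\dots,b_0+r$, and call them the \emph{noise}. Let $\tau_*$ be the smaller of $\max_i\tau_i$ and the time at which $Z_t(a_0,1)$ reaches $2h^A$. Let $\zeta$ be the first time at which $g+Z_t$ has a gradient $\ge m+3$ within $W$, or the number of jumps within $W$ reaches $h^{3A}$. Both times are functions of the path of $X$ alone.

Before $\tau_*\wedge\zeta$, the time spent in $W$ is at most $h^{2A+o(1)}$ and the rates there are at most $h^{o(1)}$. By Lemma \ref{grad} and a Poisson bound,
\begin{equation}\label{kill}
\P(\zeta\le\tau_*)=\negl,
\end{equation}
with or without the noise. Up to time $\tau_*\wedge\zeta$, the likelihood ratio of the two walks is $1+O(\eps h^{3A})$. So, up to this factor, the noisy path and the noise are distributed as the original path and an independent noise.

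From now on $\ell_t$ is the profile of the noisy walk, that is, $g+Z_t$ plus the noise. Let $\wt\ell$ equal $\ell_{\tau_1}$ up to the first $j\ge a_0+4r$ with $S_j(\ell_{\tau_1})-S_j(g)<h$, and continue it from there with the kernel $p$. For the original walk we apply the same recipe after adding independent noise to its profile. Then (i) holds, and it suffices to prove (ii) for the noisy walk.

\medskip\noindent{\it Step 2: occupation measures.}
Choose a \emph{window} of $2r$ consecutive noisy cells, and relabel the cells so that the window is $1,\dots,2r$. Let $\xi_t$ consist of $\ell_t^{\le0}$, the values at times $\tau_i\wedge t$ of the part of the profile used to define $\cG$, and a label $\eta\in\{0,1\}$. The label is $0$ until Step 7. A \emph{state} is a point $(\xi,\ell^1,\dots,\ell^{2r})$, and $\cF_a$ denotes the $\sigma$-field of $(\xi,\ell^1,\dots,\ell^a)$ on the space of states.

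Let $\tau$ be either $\tau_1\wedge\tau_*$ or $\tau_*$. Let $\rho$ be the time at which the height at a fixed vertex in cells $\le0$ reaches a fixed level above its initial value. We restrict to an event that is determined by $\xi_\rho$ and contained in $\{\rho\le\tau\}$. The walker is in cells $\le0$ at both $\rho$ and $\tau$. Define the following finite measures on states:
\begin{itemize}
\item $\alpha$ is the law of the state at time $\rho$ on $\{\rho<\zeta\}$;
\item $\alpha'$ is the law of the state at time $\tau$ on $\{\tau<\zeta\}$;
\item $\nu_x$ is the expected occupation measure of the state over $\{t\in(\rho,\tau\wedge\zeta]:X_t=x\}$;
\item $Q_{xy}=w_{xy}\nu_x$ is the expected counting measure of the states at jumps $x\to y$ during $(\rho,\tau\wedge\zeta]$.
\end{itemize}
Here $x,y$ lie in the window. These measures have mass at most $h^{3A}$, and they are carried by states with gradients at most $m+4$ in cells $0,\dots,2r$.

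Let $M=h^\kappa$, where $\kappa>0$ will be fixed in Step 5. Exponents $C$ in expressions $M^C$ will not depend on $\kappa$. The times $\rho,\tau,\zeta$ and the process $\xi$ are functions of the path, the noise outside the window, and auxiliary variables. So, by Step 1, under each of the above measures the conditional law of $\ell^{a+1}$ given $\cF_a$ has Lebesgue density at most $4\eps^{-q}$. By \eqref{psi}, its density with respect to $p(\ell^a,\cdot)$ is at most $\exp(h^{o(1)})\le e^M$.

Let $\pi$ be the measure under which the marginal of $\xi$ is the sum of the $\xi$-marginals of $\alpha$, $\alpha'$ and all $\nu_x$, and $\ell^1,\dots,\ell^{2r}$ follow the kernel $p$. All these measures have $\pi$-densities at most $e^{2rM}$. Write $f_x^b$ for the density of $\nu_x$ on $\cF_b$. Then $f^b_x$ is also the density of $Q_{xy}$ with respect to $w_{xy}\pi$, if $x,y$ lie in cells $\le b$.

By a \emph{conditional entropy} under a finite measure we mean the integral of the relative entropy of a conditional law with respect to a reference kernel. It is nonnegative and obeys the chain rule. By convexity, it cannot increase under a sub-Markov kernel that reads and changes only the conditioning variables and leaves the reference kernel unchanged. We refer to this as \emph{data processing}. Let $I_a(\cdot)$ be the conditional entropy of $\ell^{a+1}$ given $\cF_a$, with reference $p$.

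We will also use the following continuity property.
\begin{quote}
(C) Suppose that $0\le f,f'\le e^h$ on a measure space of mass at most $e^h$, and that $\int|f-f'|$ is negligible. Then $\int f\log f-\int f'\log f'$ is negligible.
\end{quote}
This follows from Jensen's inequality and the bound
\[
|s\log s-t\log t|\le|s-t|\big(2+\log^+(s\vee t)+\log^+|s-t|^{-1}\big).
\]
A conditional entropy is a difference of two such integrals, so (C) also applies to conditional entropies with bounded conditional densities. In view of \eqref{kill}, it allows us to ignore the mass lost at time $\zeta$.

\medskip\noindent{\it Step 3: entropy balance.}
Let $\cH_b(\alpha)$ and $\cH_b(\alpha')$ be the integrals $\int f\log f\,d\pi$ for the densities of these measures on $\cF_b$. Let $\cH_b(Q_{xy})=\int w_{xy}f_x^b\log f_x^b\,d\pi$. For $2\le b\le 2r$ set
\[
\Phi_b=\sum_{e:\,b-1\to b}\cH_b(Q_e)-\sum_{e:\,b\to b-1}\cH_b(Q_e),\qquad D_b=\cH_b(\alpha)-\cH_b(\alpha')-\Phi_b,
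\]
where the sums are over oriented edges between the indicated cells. These quantities are bounded by a power of $h$. For $a<b$, the chain rule gives
\begin{equation}\label{upper}
D_b-D_a\le\sum_{a\le i<b}I_i(\alpha)+|\Phi_a|+|\Phi_b| .
\end{equation}

Put $\cH_{a,b}=\cH_b-\cH_a$, the conditional entropy of cells $a+1,\dots,b$ given $\cF_a$. Rearranging terms, we find
\begin{align}
D_b-D_a={}&\Big[\cH_{a,b}(\alpha)+\sum_{e:\,a\to a-1}\cH_{a,b}(Q_e)-\cH_{a,b}(\alpha')-\sum_{e:\,a-1\to a}\cH_{a,b}(Q_e)\Big]\notag\\
&+\sum_{x\text{ in cells }a,\dots,b-1}\ \sum_{y\sim x}\big(\cH_b(Q_{yx})-\cH_b(Q_{xy})\big).\label{split}
\end{align}
A stay of the walker in cells $<a$ begins at $\rho$ or with a jump $a\to a-1$, and it ends at $\tau$ or with a jump $a-1\to a$. The transition over such a stay depends only on the position of the walker and on $\cF_a$, and it leaves cells $\ge a$ unchanged. By data processing and (C), the bracket in \eqref{split} is at least $-\negl$.

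Next fix $x$ in the second sum and let $\lambda_x=\sum_yw_{xy}$. Consider the measure
\[
\fm(y,d\ell,ds)=w_{yx}(\ell)\,\pi(d\ell)\ \lambda_x(\ell+s\delta_x)\exp\Big(-\int_0^s\lambda_x(\ell+t\delta_x)\,dt\Big)ds,\qquad y\sim x,\ s>0 ,
\]
where $\ell$ stands for the state restricted to $\cF_b$. As a function of $\ell(x)$, the density of $\pi$ is proportional to $e^{-H}$. By \eqref{dH},
\[
\Big(\frac{\partial}{\partial\ell(x)}+\lambda_x\Big)e^{-H}=\sum_yw_{yx}e^{-H}.
\]
Integrating this equation shows that the image of $\fm$ under $\ell'=\ell+s\delta_x$ is $\lambda_x\pi$. Hence, if we disregard killing during visits to $x$, the measure of the states at exits from $x$ has density $\hat f(\ell')=\fm[f_y^b(\ell)\mid\ell']$ with respect to $\lambda_x\pi$. By \eqref{kill}, $\int\lambda_x|\hat f-f_x^b|\,d\pi$ is negligible. Using (C) and the inequality $s\log(s/t)-s+t\ge(\sqrt s-\sqrt t)^2$, we obtain
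\begin{equation}\label{vertex}
\sum_{y\sim x}\big(\cH_b(Q_{yx})-\cH_b(Q_{xy})\big)\ge\frac12\int\Big(\sqrt{f^b_y(\ell)}-\sqrt{f^b_x(\ell+s\delta_x)}\Big)^2d\fm-\negl .
\end{equation}
In particular $D_b\ge D_a-\negl$.

We turn to the flux. Let $Q_a^+$ be the measure on pairs (edge, state) formed by the $Q_e$ with $e:a-1\to a$, and let $Q_a^-$ be formed by the reversed edges. Let $\Theta_a^\pm$ be the conditional entropy under $Q_a^\pm$ of $(e,\ell^a,\ell^{a+1})$ given $\cF_{a-1}$, with reference kernel obtained by normalizing $w_e\pi$. The conditional densities are again at most $e^M$.

The two reference measures have the same marginal on $\cF_{a-1}$, because $\int J_{a-1}\,p(\ell^{a-1},d\ell^a)=0$ by integration by parts. Every jump from cell $a-1$ to cell $a$ is followed by a jump back before $\tau$, and the $\cF_{a-1}$-variables do not change in between. Therefore
\begin{equation}\label{pair}
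\text{$Q_a^+$ and $Q_a^-$ agree on $\cF_{a-1}$ up to a negligible error in total variation.}
\end{equation}
The chain rule and (C) now give
\begin{equation}\label{flux}
|\Phi_a|\le\Theta_a^++\Theta_a^-+\negl,\qquad \sum_{e:\,a\to a-1}I_a(Q_e)\le\Theta_a^- .
\end{equation}

\medskip\noindent{\it Step 4: the local inequality.}
Let $a\ge2$, $j=a+M$ and $b=a+2M\le2r$. We claim that
\begin{equation}\label{local}
\Theta_a^++\Theta_a^-\le M^{C_1}(D_{a+2M}-D_a)+\negl
\end{equation}
for a constant $C_1$. In this step, a quantity is called \emph{small} if it is at most $M^C(D_b-D_a)+\negl$. Norms are those of $L^2(\pi)$, and $v_x=(f^b_x)^{1/2}$. We will show first that $v_x$ hardly depends on the cells strictly between $a-1$ and $b$, and then use \eqref{pair} to remove the dependence on the height at the right end.

Call a state \emph{tame} if its gradients in the cells under consideration are at most $m+5$. At tame states all rates lie between $h^{-o(1)}$ and $h^{o(1)}$. So a translation by a vector of $\ell^1$-norm $O(1/M)$ changes the density of $\pi$ there by at most a factor $2$. The functions $v_x$ and their translates by such vectors vanish off the tame states. Thus \eqref{split} and \eqref{vertex} show that
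\[
\int_0^{1/M}\|v_y-v_x(\cdot+s\delta_x)\|^2ds
\]
is small for $x$ in cells $a,\dots,b-1$ and $y\sim x$. Comparing $s$ with $s+t$ and averaging over $s$, we see that $\|v_x(\cdot+t\delta_x)-v_x\|^2$ is small for $|t|\le1/(2M)$. It follows that $\|v_y-v_x\|^2$ is small.

Let $v$ be one of these functions $v_x$. By the triangle inequality, $\|v_x-v\|^2$ is small for all $x$ in or adjacent to cells $a,\dots,b-1$. Likewise $\|v(\cdot+\gamma)-v\|^2$ is small for all vectors $\gamma$ supported in these cells with $|\gamma|_\infty\le M^{-3}$. If $\chi$ is a smooth product mollifier supported on such vectors, it follows that $\|v*\chi-v\|^2$ and the squared norm of the derivative of $v*\chi$ in these coordinates are small.

Given $\cF_{a-1}$ and $\ell^b$, the law under $\pi$ of the remaining coordinates is proportional to $e^{-H}$, and the Hessian of $H$ is bounded below by $2\beta\sum_e(\nabla_e\gamma)^2\ge cM^{-2}|\gamma|^2$. The Brascamp--Lieb inequality \cite{BL} gives a Poincar\'e inequality with constant $CM^2$. Applying it to $v*\chi$, we find that
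\begin{equation}\label{V}
\|v_x-V\|^2\text{ is small},\qquad\text{where } V=\pi[v\mid\cF_{a-1},\ell^b].
\end{equation}

We need a tail bound for $V^2\pi$. If $V\ne0$, the boundary values admit a tame interpolation, so the conditional minimum of $H$ is at most $M^2$. For a convex function $H$ on $\R^d$, scaling about the minimum gives $\int e^{-(H-\min H)/2}\le2^d\int e^{-(H-\min H)}$. Here $d=2qM$ and $w_e\le\beta H$. Hence
\begin{equation}\label{tail}
\int w_eV^2{\bf1}_{\{w_e>M^3\}}\,d\pi=\negl
\end{equation}
for the oriented edges $e$ between cells $j$ and $j+1$.

Let $u=\pi[V^2\mid\cF_j]$, and let $\partial$ denote differentiation along the indicator ${\bf1}_j$ of cell $j$. The function $V$ does not depend on $\ell^j$, and $\partial\log p(\ell^j,\ell^{j+1})=-J_j$. Therefore $\partial u=-\pi[J_jV^2\mid\cF_j]$. On the other hand, \eqref{pair} says that
\[
\sum\pi\big[w_{xy}v_x^2-w_{yx}v_y^2\mid\cF_j\big],
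\]
summed as in \eqref{J}, has negligible $L^1$ norm. Combine these two facts with \eqref{V}, \eqref{tail}, the bound $|v_x^2-V^2|\le2V|v_x-V|+(v_x-V)^2$ and the conditional Cauchy--Schwarz inequality. The result is
\[
|\partial u|\le\sqrt{uR_1}+R_2,
\]
where $R_1,R_2\ge0$ have small integrals. For $0\le t\le1$ this implies
\[
\Big(\sqrt{u(\ell+t{\bf1}_j)}-\sqrt{u(\ell)}\Big)^2\le C\int_0^t(R_1+R_2)(\ell+s{\bf1}_j)\,ds ,
\]
as one sees by differentiating $\sqrt{u+c'}$ along the line, where $c'$ is the integral of $R_2$ over $[0,t]$.

Let $v'=\pi[v^2\mid\cF_j]^{1/2}$. By the conditional Minkowski inequality, $\|v'-\sqrt u\|\le\|v-V\|$. Integrating the last display over the tame states, we find that $\|v'(\cdot+t{\bf1}_j)-v'\|^2$ is small for $|t|\le M^{-3}$. The same holds for translations in cells $a,\dots,j-1$, since $u$ does not depend on these cells. We repeat the mollification and the Poincar\'e inequality, now in the span of these directions and ${\bf1}_j$. The Hessian bound is unchanged, because such vectors vanish on cell $a-1$. Thus
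\[
\|v'-V'\|^2\text{ is small},\qquad\text{where }V'=\pi[v'\mid\cF_{a-1},\omega^j].
\]

The function $V'$ vanishes unless $\omega^{a-1}$ and $\omega^j$ are tame. By (G2) and \eqref{psi}, $\pi[V'^2\mid\cF_{a+1}]$ and $u_0:=\pi[V'^2\mid\cF_{a-1}]$ differ in $L^1$ by at most $\theta^M\exp(h^{o(1)})$, which is negligible. Hence $\|(f_x^{a+1})^{1/2}-\sqrt{u_0}\|^2$ is small whenever $e=(x,y)$ joins cells $a-1$ and $a$, in either direction. It remains small when weighted by $w_e$, since by (G3) the set $\{w_e>M\}$ contributes a negligible amount.

So $Q_a^\pm$, restricted to $(e,\cF_{a+1})$, is at small squared Hellinger distance from a measure whose conditional law given $\cF_{a-1}$ is the reference kernel. At the cost of a factor $4$, we may replace the $\cF_{a-1}$-marginal of that measure by the marginal of $Q_a^\pm$. Finally, $t\log t-t+1\le CM(\sqrt t-1)^2$ for $0\le t\le e^M$. This proves \eqref{local}.

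\medskip\noindent{\it Step 5: hole filling.}
Let $R=M^{C_1+3}$, and fix $\kappa$ so small that $M^{C_1}(2R+1)\le h^{1/20}$. For $R+2\le a<2r-R$, put
\[
s=\sum_{|i-a|\le R}I_i(\alpha),\qquad\Delta_k=D_{a+2Mk}-D_{a-2Mk}.
\]
If $2M(k+1)\le R$, then \eqref{upper}, \eqref{flux}, \eqref{local} and the approximate monotonicity of $D$ give
\[
\Delta_{k-1}\le s+M^{C_1}(\Delta_{k+1}-\Delta_{k-1})+\negl .
\]
Equivalently, $\Delta_{k-1}-s\le(1+M^{-C_1})^{-1}(\Delta_{k+1}-s)+\negl$. We iterate this $M^{C_1+1}$ times. Since $\Delta_k$ is bounded by a power of $h$, we obtain $\Delta_1\le s+\negl$. By \eqref{local},
\begin{equation}\label{hole}
\Theta_a^-\le M^{C_1}\sum_{|i-a|\le R}I_i(\alpha)+\negl .
\end{equation}

\medskip\noindent{\it Step 6: relaxation.}
Take $\tau=\tau_1\wedge\tau_*$, and use $S_0(\ell_t)-S_0(g)$ as a clock. For $k\ge1$, let $\rho_k$ be the time at which the clock reaches $k$. Let $\alpha_k$ and $\Theta_a^-(k)$ be the objects of Steps 2 and 3 for $\rho=\rho_k$, on the event $\{\rho_k\le\tau\}$.

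Put $k_0=h^{1/5}$, which is much larger than $rm$. Before $\zeta$, the gradient bound forces the walker to visit every cell of the window whenever the clock advances by $k_0$. So, for $k'\ge k+k_0$, the last jump $a\to a-1$ before $\rho_{k'}$ takes place after $\rho_k$, with the clock in $(k'-k_0,k')$. Thus, up to negligible mass, $\alpha_{k'}$ is obtained by restricting $Q_a^-$ to this range of the clock and applying a sub-Markov kernel to which data processing applies. Disjoint ranges of the clock are disjoint sets in $\cF_a$, and $I_a$ is additive over them. By \eqref{flux},
\begin{equation}\label{transfer}
\sum_{l=1}^{\sqrt h}I_a(\alpha_{k+lk_0})\le\Theta_a^-(k)+\negl .
\end{equation}

Let $\mathcal I\subset[2,2r-1]$ be an interval, and let $\mathcal I'$ be obtained by removing $R$ cells at each end. Sum \eqref{transfer} over $a\in\mathcal I'$ and use \eqref{hole}. We find $k'\le k+h^{7/10}$ such that
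\[
\sum_{a\in\mathcal I'}I_a(\alpha_{k'})\le h^{-1/4}\sum_{a\in\mathcal I}I_a(\alpha_k)+\negl .
\]
For $k=1$ and $\mathcal I=[2,2r-1]$, the sum on the right is at most $2rM\le h$. After any fixed number $K$ of repetitions we have $k\le h/4$, and the interval still contains $[r-R,r+R]$. So $\Theta_r^-(k)=O(h^{2-K/4})$ by \eqref{hole}.

The argument for \eqref{transfer} also applies to the part of $\alpha'$ on which the clock is at least $h/2$. It shows that $I_r$ of this part is at most $\Theta_r^-(k)+\negl$. As $K$ is arbitrary, this entropy is negligible. By the gradient bound, this part of $\alpha'$ contains all states with $S_r(\ell)-S_r(g)\ge h$.

We return to the original labels and apply Pinsker's inequality. For $a_0+r\le j<b_0$ we obtain the following statement.
\begin{quote}
$(**)$ On $\{\tau_1\le\tau_*,\ S_j(\ell_{\tau_1})-S_j(g)\ge h\}$, the conditional law of $\ell_{\tau_1}^{j+1}$ given $\ell_{\tau_1}^{\le j}$ and $(\ell^{\le a_0}_{\tau_i\wedge\tau_1})_{i\le n}$ is $p(\ell^j_{\tau_1},\cdot)$, up to a total variation error with negligible expectation.
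\end{quote}

\medskip\noindent{\it Step 7: later times.}
Let $B_0=\{2h\le Z_{\tau_1}(a_0,1)\le h^A\}$. On $B_0\cap\{\tau_1<\zeta\}$, the condition in $(**)$ holds for all $j\le a_0+4r$. Sum the errors in $(**)$ over $j$. On $B_0$, up to a negligible error in total variation, the profile $\ell_{\tau_1}$ on cells $a_0+r,\dots,a_0+4r$, followed by $\wt\ell$, is then a Markov chain with kernel $p$, given the data to its left.

Take the window $a_0+r+1,\dots,a_0+3r$, and relabel it as in Step 2. Let $\rho=\tau_1$ and $\tau=\tau_*$, and restrict to $B_0$. At time $\tau_1$, draw the label $\eta$ so that it equals $1$ with probability $(1+\varphi(\nabla\wt\ell))/3$. This does not use the noise in the window, so Steps 2--5 apply.

Let $\bar\eta=(1+\Pi[\varphi])/3$. There are $r$ steps of the chain between the window and $\wt\ell$. By (G1) and \eqref{psi}, $\alpha$ is therefore at negligible distance from a measure under which the window follows $p$ and $\eta$ is an independent Bernoulli$(\bar\eta)$ variable. By (C) and \eqref{hole}, $\Theta_r^-$ is negligible.

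Let $\Upsilon(\cdot)$ be the conditional entropy of $\eta$, with reference Bernoulli$(\bar\eta)$, given the other variables of $\cF_r$ and, in the case of $Q_r^\pm$, the edge. Then $\Upsilon(\alpha)$ is negligible. The transition over a stay in cells $<r$ does not depend on $\eta$, so data processing gives
\[
\Upsilon(\alpha')+\Upsilon(Q_r^+)\le\Upsilon(\alpha)+\Upsilon(Q_r^-)+\negl .
\]
Each $\Upsilon(Q_r^\pm)$ is the sum of two terms. The first is the analogous entropy for the $\cF_{r-1}$-marginal. By \eqref{pair}, it is the same for both signs up to a negligible error. The second is the conditional mutual information of $\eta$ and $(e,\ell^r)$. It lies in $[0,\Theta_r^\pm]$, because the reference kernel in $\Theta^\pm_r$ does not depend on $\eta$. Hence
\[
\Upsilon(\alpha')\le\Upsilon(\alpha)+\Theta_r^-+\negl=\negl .
\]
The event $B$ is contained in $B_0$ and is determined by the coordinates of $\xi_{\tau_*}$ other than $\eta$. Pinsker's inequality gives $\E[\eta-\bar\eta;B]=\negl$, which is (ii).
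\end{proof}

\section{Crossings}\label{sec:cross}

In this section we show that a crossing of order $N^2$ cells leaves an occupation time of order $N$ in most of them. The first step is a polynomial lower bound on the probability that the walker stalls in front of a level cell.

\begin{lemma}\label{stall}
For every $C_0$ there is $C$ such that the following holds for large $n$. Suppose that the segment contains cells $y-n,\dots,y+1$, that the walker starts in a cell $\le y$, that all gradients of $g$ are at most $\sqrt n$, and that $y$ is $(n,C_0)$-level for $g$. Then, with probability at least $n^{-C}$, the occupation time of some vertex $(j,1)$ with $y-n\le j\le y$ reaches $\sqrt n$ before the walker enters cell $y+1$.
\end{lemma}

\begin{proof}
First delete the cells to the right of $y$. Run the resulting walk until the time $\tau$ at which $Z_t(y,1)=10h_0$, where $h_0$ is a large constant. Put $h_i=2^ih_0$, $d_0=0$ and $d_{i+1}=d_i+h_i^2$, so that $d_i\le h_i^2/3$. Let $\cA_i$ be the event that $Z_\tau\le11h_0$ on cell $y$ and
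\[
9h_i\le S_{y-d_i}(\ell_\tau)-S_y(g)\le11h_i .
\]
By Lemma \ref{grad}, $\P(\cA_0)\ge1/2$. Since $y$ is level, $\cA_i$ implies $7h_i\le Z_\tau(y-d_i,1)\le13h_i$.

As long as $d_{i+1}\le n/2$, we apply the mirror image of Theorem \ref{equil} with $h=h_i$ and $A=3$, from cell $y-d_i$ to cell $y-d_{i+1}$. Let us check \eqref{hyp}. Edges at distance more than $n$ from $y$ have gradient at most $\sqrt n\le d(e,W)$. For the other edges we use that $y$ is level. Their gradients are at most $(\log h_i)^{2/3}$ within distance $4h_i^2$ of $y$, and at most $d(e,W)$ beyond that distance.

With $\Pi$-probability bounded below, the increments of $S$ over the block stay above $-h_i$ and end in $[9.5h_i,10.5h_i]$. By Lemma \ref{grad}, the $4r$ skipped cells contribute $o(h_i)$ outside a negligible event. Together with $\cA_i$, these events imply $\cA_{i+1}$. So \eqref{iter} holds for $P_i=\P(\cA_i)$. For the largest $i$ with $d_i\le n/2$ we obtain $\P(\cA_i)\ge n^{-C}$, and $7h_i\ge\sqrt n$.

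Now restore the deleted cells. On paths that avoid cell $y+1$ up to time $\tau$, the law of the original walk has density $e^{-\Gamma}$ with respect to the law just considered, where $\Gamma$ is the integrated rate of jumps into cell $y+1$. On $\cA_i$, $\Gamma$ is bounded by a constant depending on $h_0$ and $C_0$.
\end{proof}

From now on, $g=0$, $X_0=(0,1)$, and the segment consists of the cells $|j|\le N^3$. For $z=(x,a)\in\R\times(0,\infty)$, let
\[
\tau_N(z)=\inf\{t:\ell_t(\lfloor N^2x\rfloor,1)=\sigma Na\}.
\]
By Lemma \ref{grad} with $m=\sqrt{\log N}$, outside an event of probability $O(N^{-\infty})$,
\begin{equation}\label{global}
\text{up to time $\tau_N(z)$, all gradients are at most $2\sqrt{\log N}$ and all heights are at most $N^4$.}
\end{equation}
We will apply Theorem \ref{equil} with $h$ a power of $N$ and with $A$ so large that $h^A\ge N^4$. By \eqref{global}, the upper bound required in part (ii) of that theorem can then be ignored. The theorem also applies to the walk restarted at $\tau_N(z)$, with initial profile $\ell_{\tau_N(z)}$.

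Fix points $z,z'$, a number $\eps>0$, and a compact interval $I$ strictly to the right of the first coordinates of $z$ and $z'$. Let $\tau'=\tau_N(z')$. We consider two cases:
\[
\text{(a) $\tau=0$ and $0\notin I$;}\qquad\qquad\text{(b) $\tau=\tau_N(z)$.}
\]
Put $Y_j=S_j(\ell_{\tau'})-S_j(\ell_\tau)$. Let $\cC_N$ be the event that $\tau<\tau'$, that the walker visits every cell of $N^2I$ during $[\tau,\tau']$, and, in case (b), that $S_j(\ell_\tau)\ge\eps N$ for all $j\in N^2I$.

\begin{proposition}\label{thick}
There is $C$ such that, in both cases and for every $\eta\in(0,1)$,
\[
\limsup_{N\to\infty}N^{-2}\,\E\big[\#\{j\in N^2I:Y_j\le\eta N\};\,\cC_N\big]\le C\sqrt\eta .
\]
\end{proposition}

\begin{proof}
Let $\delta\in(0,1/4)$ be a constant to be chosen in Step 2, and let $h=N^\delta/4$.

\medskip\noindent{\it Step 1.}
Fix $u\in[N^\delta,N]$. For $j\in N^2I$, let $B_j$ be the event that $\tau<\tau'$, that $u\le Y_j<2u$, and, in case (b), that $S_i(\ell_\tau)\ge\eps N$ for all $i\le j$ in $N^2I$. We claim that
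\begin{equation}\label{occ}
\sum_j\P(B_j)\le CN^2\sqrt{u/N}.
\end{equation}

Let $n_*=(|I|+1)N^2$, $a_0=j$ and $b_0=j+4r+n_*$. Theorem \ref{equil}, applied to the walk restarted at $\tau$, gives a profile $\wt\ell'$ that follows $\ell_{\tau'}$. In case (b), the same theorem applied from time $0$, with $\tau_1=\tau$ and $\tau_2=\tau'$, gives a profile $\wt\ell$ that follows $\ell_\tau$. In case (a), put $\wt\ell=0$.

Let $\cU_j$ be the event that the increments of $S(\wt\ell')-S(\wt\ell)$, counted from cell $j+4r$, satisfy the conditions of Lemma \ref{lower}(ii) with $n=n_*$. We apply Theorem \ref{equil}(ii) first to $\wt\ell'$, conditionally on $\wt\ell$ and the path up to $\tau$. In case (b) we then apply it to $\wt\ell$. This gives
\[
\P(B_j\cap\cU_j)\ge c(u/N)^{3/2}\,\P(B_j)-O(N^{-\infty}).
\]

Suppose that \eqref{global}, $B_j$, $\cU_j$ and $B_{j'}$ hold for some $j'\ge j+4r+u^2$. Then $\wt\ell$ follows $\ell_\tau$ up to $j'$. The skipped cells change $Y$ by $o(u)$, so $\cU_j$ keeps $Y$ above $u/2>h$, and $\wt\ell'$ follows $\ell_{\tau'}$ up to $j'$. Hence $Y_{j'}\ge3u$, contradicting $B_{j'}$. So on the event \eqref{global}, at most $2u^2$ of the events $B_j\cap\cU_j$ occur. This proves \eqref{occ}.

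Summing \eqref{occ} over dyadic values of $u$, we see that the cells with $N^\delta\le Y_j\le\eta N$ contribute at most $CN^2\sqrt\eta$ to the expectation.

\medskip\noindent{\it Step 2.}
We claim that on $\cC_N$, outside a negligible event, every run of $N^{1/4}$ consecutive cells in $N^2I$ contains a cell with $Y_j\ge N^\delta$. At time $\tau$ the walker is on one side of $N^2I$. We treat the case in which it is on the left. The other case, which can occur only in (a), is its mirror image.

Put $n=N^{3\delta}$, and choose $N^{1/4}/(4n)$ candidate cells in the run, at distance at least $3n$ from each other and from its ends. Let $C_0$ be as in Lemma \ref{lower}(i). In case (a), all candidates are $(n,C_0+3)$-level for $\ell_\tau$. In case (b), at least a fraction $n^{-C}/2$ of them are, outside a negligible event, provided $\delta$ is small. Indeed, this holds under $\Pi$ with constant $C_0$, by Lemma \ref{lower}(i), mixing and a binomial tail bound. Theorem \ref{equil} transfers it to $\ell_\tau$ on the event that $S_j(\ell_\tau)\ge\eps N$ along the run.

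For each level candidate $y$, apply Lemma \ref{stall} at the first entrance to cell $y-n-1$ after $\tau$. At that time the cells $\ge y-n$ have not changed since $\tau$, and \eqref{global} supplies the bound on all gradients. Each attempt ends before the next one begins, and each succeeds with conditional probability at least $n^{-C}$. Choose $\delta$ so that $n^{2C+1}\le N^{1/8}$. The probability that all attempts are completed before $\tau'$ and fail is then negligible. This proves the claim.

By \eqref{global}, $Y$ changes by $o(N^\delta)$ from one cell to the next. So every cell with $Y_j<N^\delta$ is within distance $N^{1/4}$ of a cell with $N^\delta\le Y_j<2N^\delta$. By \eqref{occ}, the cells with $Y_j<N^\delta$ contribute at most $CN^{1/4}N^{3/2+\delta/2}=o(N^2)$.
\end{proof}

\section{Convergence and recurrence}\label{sec:conv}

We first recall what we need about the true self-repelling motion. These facts are proved in \cite{TW} and summarized in \cite[Section 2.1]{KP}.

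The process $\fX$ is continuous and starts at $0$. It has a jointly continuous occupation density $\fL_t(y)$. For $z=(x,a)\in\R\times(0,\infty)$, let
\[
\ft(z)=\inf\{t:\fL_t(x)>a\},\qquad\Lambda_z=\fL_{\ft(z)} .
\]
Then $\fX_{\ft(z)}=x$ and $\ft(z)=\int\Lambda_z<\infty$. For finitely many points $z=(x,a)$, the \emph{forward curves} $(\Lambda_z(y))_{y\ge x}$ are standard Brownian motions started from $a$, reflected at $0$ while $y<0$ and absorbed at $0$ while $y\ge0$. They are independent until they meet, and they coalesce when they meet. The \emph{backward curves} are given by
\begin{equation}\label{dual}
\Lambda_z(y)=\sup\{b>0:\Lambda_{(y,b)}(x)<a\},\qquad y<x,
\end{equation}
with $\sup\emptyset=0$. The times $\ft(z)$ for rational $z$ are dense in $[0,\infty)$, because $\fL_t-\fL_s$ is positive on an open set whenever $s<t$.

Define
\[
\Lambda^N_z(y)=\frac{\ell_{\tau_N(z)}(\lfloor N^2y\rfloor,1)}{\sigma N}.
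\]

\begin{theorem}\label{RK}
Jointly for any finite set of points $z$, the pairs $\big(\Lambda_z^N,\tau_N(z)/(q\sigma N^3)\big)$ converge in law to $(\Lambda_z,\ft(z))$, with the uniform topology on curves. The variables $N^{-2}\max_{t\le\tau_N(z)}|\bar X_t|$ are tight.
\end{theorem}

\begin{proof}
{\it Step 1: tightness.} We use Theorem \ref{equil} with $h=\sqrt N$. Suppose that $\Lambda_z^N$ oscillates by more than $3\eps$ on an interval of length $\delta$ to the right of $x$. Let $j$ be the first cell of this interval at which $\Lambda_z^N\ge\eps$. Given \eqref{global}, the curve must move by $\eps/2$ after $j$, within the interval. The events specifying $j$ are disjoint. Applying Theorem \ref{equil} with $a_0=j$ and summing over $j$, we bound the probability by
\[
\Pi\Big(\max_{k\le\delta N^2}|S_k-S_0|\ge\eps\sigma N/3\Big)+o(1).
\]
The limit as $N\to\infty$ is $o(\delta)$. The same holds to the left of $x$. Thus the curves are tight for locally uniform convergence, with continuous limits.

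Let $(\Lambda_z)$ denote, for the rest of this proof, a subsequential limit over a countable set of points containing the given points and all rational ones. Any two of these curves are ordered. Theorem \ref{equil} has the following consequence for $y\ge x$. Condition on the values up to $y$ of all curves started at or before $y$. Then, on $\{\Lambda_z(y)>0\}$, the curve $\Lambda_z$ evolves after $y$ as a standard Brownian motion until it hits $0$. In particular,
\begin{equation}\label{mart}
\phi(\Lambda_z(y))-\frac12\int_x^y\phi''(\Lambda_z(s))\,ds
\end{equation}
is a martingale in the joint filtration of the forward curves, for every $\phi\in C_b^2$ that is constant near $0$.

\medskip\noindent{\it Step 2: one curve.}
Suppose that $x<0$. The walker crosses every compact subinterval of $(x,0)$ before $\tau_N(z)$. By Proposition \ref{thick}(a), the zeros of $\Lambda_z$ in $(x,0)$ have Lebesgue measure zero. By approximation, \eqref{mart} is then a martingale on $[x,0]$ for every $\phi\in C_b^2$ with $\phi'(0)=0$. So $\Lambda_z$ is a reflecting Brownian motion on $[x,0]$. The mirror statement holds for backward curves when $x>0$.

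Let $\Lambda_z^\circ\le\Lambda_z$ be obtained by absorbing $\Lambda_z$, in each direction, at its first zero outside the interval between $x$ and $0$. Its law in each direction is now known. Take $y>x\vee0$ and $b>0$, both rational. If $\Lambda_z^N(y)>b$, then $\tau_N(y,b)<\tau_N(z)$, and so $\Lambda^N_{(y,b)}(x)<a$. Therefore
\[
\P(\Lambda_z(y)>b)\le\P(\Lambda_{(y,b)}(x)\le a)\le\P(\Lambda^\circ_{(y,b)}(x)\le a)=\P(\Lambda_z^\circ(y)>b).
\]
The equality follows from the reflection principle. Indeed, if $B$ and $B'$ are independent Brownian motions, then both sides equal $\P(|b+B_{y-x}|<a)$ when $x\ge0$, and both equal $\P(|b+B_y|<|a+B'_{|x|}|)$ when $x<0$. We conclude that $\Lambda_z=\Lambda_z^\circ$ to the right of $x$, and by symmetry also to the left.

\medskip\noindent{\it Step 3: several curves.}
In the joint filtration, each forward curve is a martingale plus its local time at $0$, and the latter grows only while $y<0$. Of two ordered curves, the upper one gains no more local time than the lower one. So their difference is a nonnegative supermartingale, and the curves coalesce when they meet.

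Let $y$ be a rational number to the right of the starting points of two curves. Apply Theorem \ref{equil} to the walk restarted at $\tau_N(z)$. On $\{\Lambda_{z'}(y)>\Lambda_z(y)\}$, it shows that from $y$ until the curves meet, $\Lambda_{z'}$ has the increments of a Brownian motion independent of $\Lambda_z$. So the covariation of two curves vanishes while they are apart. By L\'evy's characterization, the forward curves are independent until they meet.

For rational $y<x$ and $b>0$, the order of $\tau_N(z)$ and $\tau_N(y,b)$ can be read from either profile. Since $\Lambda_{(y,b)}(x)\ne a$ almost surely, we obtain \eqref{dual} in the limit. This identifies the joint law of the curves.

\medskip\noindent{\it Step 4: ranges and times.}
Use a Skorokhod representation in which the curves converge almost surely. If the limits of the profiles at $\tau$ and $\tau'$ agree on $I$, then for large $N$ every cell of $N^2I$ is counted in Proposition \ref{thick}. Letting $\eta\to0$, we get
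\begin{equation}\label{nospike}
\P\big(\cC_N\text{ holds and the two limiting profiles agree on }I\big)\longrightarrow0 .
\end{equation}
The curve $\Lambda_z$ has compact support. Case (a) of \eqref{nospike} with $I=[L,L+1]$, and its mirror image, show that the rescaled range up to $\tau_N(z)$ is tight. So the curves converge uniformly on $\R$. Finally, $\tau_N(z)$ is the sum of all occupation times, and \eqref{global} gives $\tau_N(z)/(q\sigma N^3)-\int\Lambda_z^N\to0$ in probability.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be the walk \eqref{model} on an arbitrary strip, with $\beta>0$, $X_0=(0,1)$ and $\ell_0=0$. Almost surely it visits every vertex infinitely often. The conclusions of Theorem \ref{RK} hold for this walk, and \eqref{limit} holds in the topology of locally uniform convergence.
\end{theorem}

\begin{proof}
By tightness of the range, the walks on the strip and on the segment can be coupled so that they agree up to $\tau_N(z)$ with probability tending to one. So Theorem \ref{RK} and \eqref{nospike} hold on the strip. Taking $z=(0,1)$, we see that the total time spent at the starting vertex is at least $\sigma N$ with probability tending to one, and hence is infinite almost surely. Recurrence follows from the observation at the start of Section \ref{sec:grad}.

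Put $X^N_t=N^{-2}\bar X_{q\sigma N^3t}$. Given any sequence $N\to\infty$, use a Skorokhod representation in which the convergence of Theorem \ref{RK} is almost sure for all rational $z$. The limiting curves determine $\fL$ and $\fX$. Pass to a subsequence along which, almost surely, \eqref{global} eventually holds for each rational $z$, and each of the events in \eqref{nospike} or its mirror image, with rational $z,z',I,\eps$, eventually fails. It suffices to prove that along this subsequence, whenever $t_N\to t$, the left side of \eqref{limit} at $t_N$ converges to $(\fX_t,\fL_t(\fX_t))$.

Suppose that $X^N_{t_N}>\fX_t+2\delta$ infinitely often, for some $\delta>0$. Choose rational $z,z'$ with $\ft(z)<t<\ft(z')$ and $\fX<\fX_t+\delta$ on $[\ft(z),\ft(z')]$. If $t=0$, use time $0$ and the zero profile in place of $z$. The interval $I_0=[\fX_t+\delta,\fX_t+2\delta]$ lies to the right of $z$ and $z'$, and $\Lambda_z=\Lambda_{z'}$ on $I_0$. Infinitely often, the walker crosses $N^2I_0$ between $\tau_N(z)$ and $\tau_N(z')$.

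If $\Lambda_{z'}$ vanishes on $I_0$, this contradicts case (a) of \eqref{nospike} on a rational subinterval not containing $0$. Otherwise $\Lambda_z$ is bounded away from $0$ on a rational subinterval, and we contradict case (b). The same argument applies on the left, so $X^N_{t_N}\to\fX_t$.

For any rational $z,z'$ with $\ft(z)<t<\ft(z')$, the second coordinate in \eqref{limit} at $t_N$ eventually lies between $\Lambda_z^N(X^N_{t_N})-o(1)$ and $\Lambda_{z'}^N(X^N_{t_N})+o(1)$, by monotonicity of $\ell$ and \eqref{global}. Its limit points therefore lie between $\fL_{\ft(z)}(\fX_t)$ and $\fL_{\ft(z')}(\fX_t)$. Letting $\ft(z)$ and $\ft(z')$ tend to $t$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APP} D. Amit, G. Parisi and L. Peliti, Asymptotic behavior of the ``true'' self-avoiding walk. {\it Phys. Rev. B} {\bf 27} (1983), 1635--1645.

\bibitem{BL} H. J. Brascamp and E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. {\it J. Funct. Anal.} {\bf 22} (1976), 366--389.

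\bibitem{ETW} A. Erschler, B. T\'oth and W. Werner, Some locally self-interacting walks on the integers. arXiv:1011.1102.

\bibitem{H} N. Herrndorf, A functional central limit theorem for weakly dependent sequences of random variables. {\it Ann. Probab.} {\bf 12} (1984), 141--153.

\bibitem{HS} R. Holley and D. Stroock, In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state. {\it Comm. Math. Phys.} {\bf 55} (1977), 37--45.

\bibitem{HTV} I. Horv\'ath, B. T\'oth and B. Vet\H o, Diffusive limits for ``true'' (or myopic) self-avoiding random walks and self-repellent Brownian polymers in $d\ge3$. {\it Probab. Theory Related Fields} {\bf 153} (2012), 691--726.

\bibitem{KMMP} E. Kosygina, L. Mar\^ech\'e, T. Mountford and J. Peterson, Functional limit theorems for self-interacting random walks. arXiv:2610.28935.

\bibitem{KP} E. Kosygina and J. Peterson, Convergence of rescaled ``true'' self-avoiding walks to the T\'oth--Werner ``true'' self-repelling motion. arXiv:2502.10960.

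\bibitem{MT} I. Marcovici and S. Taati, Positive-rate PCA and IPS with stationary Bernoulli measures are rapidly forgetful. arXiv:2605.16904.

\bibitem{NR} C. M. Newman and K. Ravishankar, Convergence of the T\'oth lattice filling curve to the T\'oth--Werner plane filling curve. {\it ALEA} {\bf 1} (2006), 333--345.

\bibitem{Ng} T.-M. Nguyen, ``True'' self-avoiding walks on general trees. arXiv:2604.24389.

\bibitem{Sch} H. H. Schaefer, {\it Banach Lattices and Positive Operators}. Springer, 1974.

\bibitem{TTV} P. Tarr\`es, B. T\'oth and B. Valk\'o, Diffusivity bounds for 1D Brownian polymers. {\it Ann. Probab.} {\bf 40} (2012), 695--713.

\bibitem{T} B. T\'oth, The ``true'' self-avoiding walk with bond repulsion on $\Z$: limit theorems. {\it Ann. Probab.} {\bf 23} (1995), 1523--1556.

\bibitem{TV} B. T\'oth and B. Vet\H o, Continuous time `true' self-avoiding random walk on $\Z$. {\it ALEA} {\bf 8} (2011), 59--75.

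\bibitem{TW} B. T\'oth and W. Werner, The true self-repelling motion. {\it Probab. Theory Related Fields} {\bf 111} (1998), 375--452.

\bibitem{W} K.-O. Widman, H\"older continuity of solutions of elliptic systems. {\it Manuscripta Math.} {\bf 5} (1971), 299--308.

\end{thebibliography}

\end{document}
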